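\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\bm}{\mathbf m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Locality of the extinction rate for the contact process\\ on general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the extinction time of the contact process on a locally convergent sequence of finite graphs, assuming only a moment bound on the degrees and superlinear volume growth around most vertices. We prove that, for every infection rate, the logarithm of the extinction time divided by the number of vertices converges to a constant. This constant depends only on the limit graph and is continuous in the infection rate. In particular, the threshold for exponentially long survival is determined by the local limit. When the limit is nonamenable, we prove that the threshold is exactly the critical rate of the limit. No homogeneity, independence or global expansion is required. Above the threshold, the normalized extinction time is asymptotically exponential. The main tool is an inequality, obtained by folding the time axis, which compares the probabilities of extinction by times $t$ and $2t$.
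\end{abstract}

\section{Introduction}

The \emph{contact process} with \emph{infection rate} $\lambda>0$ on a locally finite graph $G=(V,E)$ describes a random set $\xi_t\subseteq V$ of infected vertices. Each of them recovers at rate $1$ and sends the infection along each of its edges at rate $\lambda$. For finite $G$, this is the Markov chain with generator
\begin{equation}\label{eq:gen}
\cL f(S)=-\sum_{x\in S}\nabla_xf(S)+\lambda\sum_{(x,y)\in\partial S}\nabla_yf(S),\qquad S\subseteq V.
\end{equation}
Here $\nabla_xf(S)=f(S\cup\{x\})-f(S\setminus\{x\})$, and $\partial S$ is the set of oriented edges $(x,y)$ with $x\in S$ and $y\notin S$. The basic theory can be found in \cite{Lig}.

On an infinite connected graph, the \emph{critical rate} $\lambda_c(G)$ is the infimum of the rates at which a single infection has positive probability of reaching infinitely many vertices. This is the threshold for global survival. On a finite graph the infection always disappears, and the object of interest is the \emph{extinction time}
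\[
\tau_G=\inf\{t:\xi_t=\varnothing\},\qquad\text{where }\xi_0=V.
\]
Write $|G|$ for the number of vertices. If $G$ is a good approximation of an infinite graph, one expects $\tau_G$ to be exponentially large in $|G|$ precisely when the process on the infinite graph is supercritical.

This has been confirmed for several families, including boxes of $\Z^d$ \cite{DS88,Mo99}, random regular graphs \cite{LS17,MV16} and the configuration model \cite{NNS22,JLM25}. The finer statement that $|G|^{-1}\log\tau_G$ has a limit is known for boxes \cite{DS88,Mo99} and truncated regular trees \cite{CMMV14}. When $\lambda>\lambda_c(\Z)$, it is also known for several percolation models and for truncated Galton--Watson trees \cite{SV18}. Each of these proofs uses the self-similarity or the independence of the model at hand.

The general notion of approximation is local convergence \cite{BS01,AL07}. Let $o_n$ be a uniformly chosen vertex of a finite graph $G_n$, and let $B(x,r)$ denote the ball of radius $r$ around $x$. The sequence $(G_n)$ \emph{converges locally} to a random rooted graph $(\bG,o)$ if, for every $r$, the rooted ball $B(o_n,r)$ converges in law to $B(o,r)$. The following results hold without reference to a model.

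\begin{theorem}\label{thm:known}
\begin{itemize}
\item[(i)] \cite{MMVY16,SV17} Let $\lambda>\lambda_c(\Z)$ and $\varepsilon>0$. There is $c>0$ such that every connected graph with $2\le|G|<\infty$ satisfies $\E_\lambda[\tau_G]\ge\exp\{c|G|/(\log|G|)^{1+\varepsilon}\}$. Under a uniform bound on the degrees, the logarithm can be omitted.
\item[(ii)] \cite{JLM25} Let $G_n$ be connected graphs with $|G_n|\to\infty$ and $\deg(o_n)$ uniformly integrable, converging locally to an ergodic limit $(\bG,o)$. If $\lambda<\lambda_c(\bG)$, then $\P_\lambda[\tau_{G_n}>e^{c|G_n|}]\to0$ for every $c>0$.
\end{itemize}
\end{theorem}

These results do not cover the rates between $\lambda_c(\bG)$ and $\lambda_c(\Z)$, which is where the transition takes place. The difficulty is that local convergence describes the process only for bounded times. Our purpose is to show that, under a weak geometric condition, it nevertheless determines the exponential order of the extinction time at every infection rate.

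Call a sequence of finite connected graphs with $|G_n|\to\infty$ \emph{admissible} if, for some $\delta\in(0,1]$,
\begin{gather}
\Delta:=\sup_n\E\big[\deg(o_n)^{1+\delta}\big]<\infty,\tag{A1}\label{A1}\\
\lim_{R\to\infty}\liminf_{n\to\infty}\P\Big[\,|B(o_n,r)|>\min\big(r^{1+\delta},|G_n|/2\big)\text{ for all integers }r\ge R\Big]=1.\tag{A2}\label{A2}
\end{gather}
Condition \eqref{A2} says that the graph has dimension larger than one when seen from most of its vertices. It holds, for example, for boxes and tori in dimension at least two, truncated regular trees and bounded-degree expanders. It allows cut vertices and long dangling paths. Our main results are the next two theorems.

\begin{theorem}\label{thm:rate}
Let $(G_n)$ be admissible and converge locally to $(\bG,o)$. There is a continuous nondecreasing function $\gamma:(0,\infty)\to[0,\infty)$, depending only on the law of $(\bG,o)$, such that for every $\lambda>0$,
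\[
\frac{\log\E_\lambda[\tau_{G_n}]}{|G_n|}\longrightarrow\gamma(\lambda)
\qquad\text{and}\qquad
\frac{\log\tau_{G_n}}{|G_n|}\longrightarrow\gamma(\lambda)\ \text{ in probability}.
\]
\end{theorem}

Thus exponential survival has a sharp threshold, which is the same for all admissible sequences with a given limit.

Local limits are unimodular. Such a limit is called \emph{amenable}, or hyperfinite, if for every $\varepsilon>0$ it carries a unimodular bond percolation with only finite clusters, in which the expected number of closed edges at $o$ is at most $\varepsilon$; see \cite[Section 8]{AL07}. Otherwise it is \emph{nonamenable}. All unimodular trees with mean degree larger than $2$ are nonamenable, and so are Cayley graphs of nonamenable groups.

\begin{theorem}\label{thm:threshold}
In the setting of Theorem \ref{thm:rate}, suppose that $(\bG,o)$ is nonamenable and that $\lambda_c(\bG)$ is almost surely equal to a constant $\lambda_c$ (as it is when the limit is ergodic). Then
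\[
\gamma(\lambda)>0\quad\text{if and only if}\quad\lambda>\lambda_c .
\]
\end{theorem}

For instance, the threshold found in \cite{LS17,MV16} for random $d$-regular graphs is the threshold of every admissible sequence of $d$-regular graphs with diverging girth. Such graphs can be far from expanders: one may put a large-girth expander at each site of a planar torus and join neighboring copies by switching a single pair of edges. More generally, the theorem covers all admissible locally tree-like graphs whose limit is ergodic and has mean degree above $2$, whatever the correlations between their degrees.

We also obtain the exponential law in the whole phase of exponential survival. For $\lambda>\lambda_c(\Z)$ it was proved on arbitrary connected graphs in \cite{SV17}.

\begin{theorem}\label{thm:law}
In the setting of Theorem \ref{thm:rate}, if $\gamma(\lambda)>0$ then $\tau_{G_n}/\E_\lambda[\tau_{G_n}]$ converges in distribution to $\mathrm{Exp}(1)$.
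\end{theorem}

One question is left open. For amenable limits, Theorem \ref{thm:rate} shows that the threshold is local, but we do not prove that it always equals $\lambda_c(\bG)$. It is enough to check this on one admissible sequence; thus by \cite{Mo99} it holds whenever the limit is $\Z^d$, $d\ge2$. We also note that no bound better than $e^{o(|G_n|)}$ can hold below the threshold. Indeed, attaching a highly supercritical graph with $o(|G_n|)$ vertices does not change the limit.

We now describe the proofs. They concern the quantity $\Gamma(t)=-\log\P[\tau_G\le t]$. Extinction by time $2t$ means that, at time $t$, the infected set is disjoint from the set of vertices whose infection would last until time $2t$. By self-duality, these two sets are independent copies of $\xi_t$. For a fixed $U\subseteq V$, Harris' inequality gives
\[
\P[\xi_t\subseteq U]\cdot\P[\xi_t\subseteq V\setminus U]\le\P[\xi_t=\varnothing].
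\]
So $\Gamma(t)-\Gamma(2t)$ is at most the logarithm of the number of sets $U$ needed to separate the two copies. We show that, given extinction, the two copies rarely come close to each other, and therefore few sets are needed. This is the folding inequality, Proposition \ref{prop:fold}.

Under \eqref{A2}, the losses in successive doublings are summable, apart from a term $\log2$ per doubling. This reduces Theorem \ref{thm:rate} to the locality of $\Gamma(t)$ for fixed $t$, which we prove by a stochastic control argument. For Theorem \ref{thm:threshold}, we first use survival to obtain a weak lower bound at one time. Nonamenability then provides families of only $e^{o(|G|)}$ approximate separating sets, and this bound persists through all doublings.

Several ingredients adapt known ideas. Lemma \ref{lem:miss} is a two-arm estimate in the spirit of \cite{AKN87}, proved through a level-one inequality as in \cite{Ta96}. In Proposition \ref{prop:seed}, a small increase of $\lambda$ absorbs the nonlinearity of the process at low density, as in the differential inequalities of \cite{AB87,AJ07}. The extraction of an expanding subgraph in Lemma \ref{lem:spectral} follows \cite{BLS99}. The appendix uses Fleming's logarithmic transformation \cite{Fl78} and the level-set rounding familiar from submodular minimization \cite{Lo83}. The passage from coupling to the exponential law goes back to \cite{CGOV84,Mo93}.

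Section \ref{s:tools} sets up the notation, proves the folding inequality and constructs the separating families. The three theorems are proved in Section \ref{s:proofs}. Two statements about bounded times are proved in the appendix.

\section{Preliminaries and main tools}\label{s:tools}

\subsection{Notation and standard facts}

Throughout, $G=(V,E)$ is a finite graph and $N=|G|$. When $G=G_n$ belongs to a sequence, we often omit the index. We use the graphical construction: vertices carry recovery marks at rate $1$, and oriented edges carry transmissions at rate $\lambda$. An \emph{infection path} moves forward in time, avoids the marks, and jumps only along transmissions. We write $\xi^X_t$ for the set of vertices reached at time $t$ from $X\times\{0\}$, and $\xi_t=\xi^V_t$. An event is \emph{increasing} if it is preserved by adding transmissions and deleting marks.

We use three standard facts.
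\begin{itemize}
\item \emph{Self-duality.} The construction is invariant in law under reversing both time and the direction of the transmissions.
\item \emph{Harris' inequality.} Two increasing functions, or two decreasing functions, are nonnegatively correlated. This remains true if they also depend monotonically on a random initial set with independent coordinates.
\item \emph{Time change.} Running the process $v$ times faster gives recovery rate $v$ and infection rate $v\lambda$. Hence
\begin{equation}\label{eq:timechange}
\text{if }1\le v\le\lambda'/\lambda,\text{ then }\xi^X_s\text{ under }\P_{\lambda'}\text{ dominates }\xi^X_{vs}\text{ under }\P_\lambda .
\end{equation}
\end{itemize}
Finally, suppose that $\E[e^{uZ}]\le e^{vu^2/2}$ for all $u\ge0$. Jensen's inequality gives $u\,\E[Z\mid\cE]\le vu^2/2-\log\P[\cE]$ for any event $\cE$ of positive probability. Optimizing in $u$,
\begin{equation}\label{eq:subg}
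\E[Z\mid\cE]\le\sqrt{2v\log(1/\P[\cE])}.
\end{equation}

\subsection{Some estimates at a fixed time}

Let
\[
\Gamma(\lambda,t)=\Gamma_G(\lambda,t)=-\log\P_\lambda[\tau_G\le t].
\]
This is nondecreasing in $\lambda$ and nonincreasing in $t$. We need a version with thinned endpoints. Given $A\subseteq V$ and $a>0$, let $X$ and $Y$ be independent random subsets of $A$, each containing every vertex of $A$ independently with probability $1-e^{-a}$. Set
\[
\Gamma^{A,a}(\lambda,t)=-\log\P_\lambda[\xi^X_t\cap Y=\varnothing]=-\log\E_\lambda\big[e^{-a|\xi^X_t\cap A|}\big].
\]
Clearly $\Gamma^{A,a}\le\Gamma$. Considering the event $X=\varnothing$ shows that $\Gamma^{A,a}\le aN$. We also put
\[
\pi_x=\frac{1-e^{-1}}{1+\lambda\deg(x)} .
\]

\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(i)] \cite[Lemma 4.5]{MMVY16} For all $t>0$, $\P[\tau_G\le t]\le t/\E[\tau_G]$.
\end{itemize}
Moreover, for $t\ge1$:
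\begin{itemize}
\item[(ii)] $\Gamma(\lambda,t)\le\sum_x\P[x\in\xi_{t-1}]\log(1/\pi_x)$;
\item[(iii)] $\partial_\lambda\Gamma(\lambda,t)\le\sqrt{4|E|\,t\,\Gamma(\lambda,t)/\lambda}$;
\item[(iv)] $\Gamma(\lambda,t)\le\Gamma^{A,a}(\lambda,t)+2\sum_{x\notin A}\log(1/\pi_x)+2e^{-a}\sum_{x}1/\pi_x$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) holds because $\P[\tau_G>kt]\le\P[\tau_G>t]^k$ by attractiveness.

Let $D_x$ be the decreasing event that $x$ has a recovery mark before time $1$ and before its first outgoing transmission. These events are independent, and $\P[D_x]\ge\pi_x$. So the process started from $S$ dies by time $1$ with probability at least $\prod_{x\in S}\pi_x$. The Markov property and Jensen's inequality give (ii).

For (iii), let $Z$ be the number of transmissions in $[0,t]$, a Poisson variable with mean $v=2\lambda|E|t$. Differentiating the likelihood ratio gives $\lambda\,\partial_\lambda\Gamma=\E[v-Z\mid\tau_G\le t]$. Since $\E[e^{u(v-Z)}]\le e^{vu^2/2}$ for $u\ge0$, we can apply \eqref{eq:subg}.

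For (iv), fix $X$ and $Y$. Suppose that $\xi^X_t\cap Y=\varnothing$, that $D_x$ occurs for all $x\notin X$, and that the time reversal of $D_y$ in $[0,t]$ occurs for all $y\notin Y$. Then $\tau_G\le t$. By Harris' inequality,
\[
\P[\xi^X_t\cap Y=\varnothing\mid X,Y]\le\P[\tau_G\le t]\prod_{x\notin X}\pi_x^{-1}\prod_{y\notin Y}\pi_y^{-1}.
\]
Each of the two products has mean at most $\prod_{x\notin A}\pi_x^{-1}\prod_{x\in A}(1+e^{-a}/\pi_x)$.
\end{proof}

Under \eqref{A1}, and for $\lambda$ in a bounded set, the Cauchy--Schwarz inequality provides a constant $C$ such that, for all $(p_x)\in[0,1]^V$,
\begin{equation}\label{eq:pi}
\sum_x1/\pi_x\le CN,\qquad\sum_xp_x\log(1/\pi_x)\le C\Big(N\sum_xp_x\Big)^{1/2}.
\end{equation}
In particular $\Gamma(\lambda,t)\le CN$ for $t\ge1$. The next two statements are proved in the appendix.

\begin{proposition}\label{prop:fixed}
Let $(G_n)$ satisfy \eqref{A1} and converge locally to $(\bG,o)$. For all $\lambda>0$ and $t\ge1$, the limit
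\[
\gamma_t(\lambda)=\lim_{n\to\infty}\Gamma_{G_n}(\lambda,t)/|G_n|
\]
exists and depends only on the law of $(\bG,o)$.
\end{proposition}

\begin{lemma}\label{lem:large}
For all $\lambda,M,\varepsilon>0$ there are $T\ge1$ and $K\in\mathbb N$ such that, for every finite graph and every vertex $x$,
\[
\P_\lambda\Big[\xi^{\{x\}}\text{ infects at least $K$ distinct vertices, and }\int_0^T|\xi^{\{x\}}_s|\,ds<MT\Big]\le\varepsilon .
\]
\end{lemma}

\subsection{A folding inequality and its iteration}

Fix a horizon $T$ and sets $X,Y\subseteq V$, possibly random but independent of the graphical construction. Let $\hat\xi_s$ be the set of vertices $y$ such that an infection path leads from $(y,s)$ to $Y\times\{T\}$. Let $\cE=\{\xi^X_T\cap Y=\varnothing\}$. Our first lemma says that, given $\cE$, the forward and backward processes are rarely close to each other. For $\sigma>0$ and an integer $r\ge1$, put
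\[
q=q(\lambda,\sigma,r)=e^{-2\sigma}\big(1-e^{-\lambda\sigma/r}\big)^r .
\]

\begin{lemma}\label{lem:miss}
Let $s_0<\dots<s_L$ be times in $[0,T]$ with spacing $\sigma$. For $1\le j\le m$, let $x_j$ and $y_j$ be joined by a path of length at most $r$, possibly zero, and suppose that these paths are vertex-disjoint. Then
\[
\sum_{i=1}^L\sum_{j=1}^m\P\big[x_j\in\xi^X_{s_{i-1}},\ y_j\in\hat\xi_{s_i}\,\big|\,\cE\big]\le\frac1q\sqrt{Lm\log(1/\P[\cE])}.
\]
\end{lemma}

\begin{proof}
Call \emph{block} $(i,j)$ the marks and transmissions on the $j$th path during $(s_{i-1},s_i]$. Let $O_{ij}$ be the event that this block contains an infection path from $(x_j,s_{i-1})$ to $(y_j,s_i)$. These events are increasing and independent. Cutting the time interval into equal parts, one for each edge of the path, shows that $\P[O_{ij}]\ge q$.

Let $\mathcal F$ be generated by $X$, $Y$ and everything outside block $(i,j)$. The event $M_{ij}=\{x_j\in\xi^X_{s_{i-1}},\,y_j\in\hat\xi_{s_i}\}$ belongs to $\mathcal F$. Since $\cE$ is decreasing, Harris' inequality shows that
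\[
\E\big[(\P[O_{ij}]-\one_{O_{ij}})\one_\cE\mid\mathcal F\big]\ge0 .
\]
On $M_{ij}$, the events $O_{ij}$ and $\cE$ are incompatible, so the left-hand side equals $\P[O_{ij}]\,\P[\cE\mid\mathcal F]$ there. Hence
\[
q\,\P[M_{ij}\mid\cE]\le\E\big[\P[O_{ij}]-\one_{O_{ij}}\mid\cE\big].
\]
Sum over $i$ and $j$ and apply \eqref{eq:subg}, with $v=Lm/4$ by Hoeffding's lemma.
\end{proof}

The geometry of the graph enters only through the following notion, in which $\delta\in(0,1]$ is fixed.

\begin{definition}
Let $A\subseteq V$ and let $r\ge2$ be an integer. An \emph{$r$-separator of $A$ with error $b$} consists of a subgraph $H$ of $G$ and a family $\cU$ of subsets of $A$ such that:
\begin{itemize}
\item $H$ contains the vertices of $A$, and its degrees are at most $r^{2/\delta}$;
\item whenever $S,S'\subseteq A$ are at distance larger than $r$ in $H$, some $U\in\cU$ satisfies $|S\setminus U|+|S'\cap U|\le b$.
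\end{itemize}
The \emph{separation cost} $\Sigma^{A,a}(r)$ is the least value of $\log|\cU|+ab$ over all $r$-separators of $A$.
\end{definition}

Set $\Lambda(r)=(r+1)\,r^{4(r+1)/\delta}/q(\lambda,\sigma,r)$. This is nonincreasing in $\lambda$, and $\log\Lambda(r)=O(r\log r)$ for fixed $\lambda,\sigma,\delta$.

\begin{proposition}[Folding]\label{prop:fold}
Let $L\ge1$ be an integer with $\ell:=\sigma L<t$, and let $\lambda'=\lambda t/(t-\ell)$. For all $A\subseteq V$, $a>0$ and $r\ge2$,
\[
\Gamma^{A,a}(\lambda',2t-\ell)\ \ge\ \Gamma^{A,a}(\lambda,t)-\Sigma^{A,a}(r)-aN\Lambda(r)\sqrt{a/L}.
\]
\end{proposition}

\begin{proof}
We work under $\P_{\lambda'}$ with $T=2t-\ell$ and with $X,Y$ as in the definition of $\Gamma^{A,a}$. Thus $-\log\P_{\lambda'}[\cE]=\Gamma^{A,a}(\lambda',T)\le aN$. Let $s_i=t-\ell+i\sigma$ for $0\le i\le L$. Fix an optimal separator $(H,\cU)$, with error $b$.

Call an ordered pair of vertices \emph{close} if their distance in $H$ is at most $r$, and choose a shortest path in $H$ for each close pair. Balls of radius $r$ in $H$ have at most $r^{2(r+1)/\delta}$ vertices. So each chosen path meets at most $(r+1)r^{4(r+1)/\delta}$ chosen paths, itself included. By greedy coloring, the close pairs split into at most this many classes of vertex-disjoint paths. Each class has at most $N$ elements.

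Apply Lemma \ref{lem:miss} to every class and average over $i$. We find a deterministic $i$ such that, with
\[
S=\xi^X_{s_{i-1}}\cap A,\qquad S'=\hat\xi_{s_i}\cap A,
\]
the number $Z$ of close pairs in $S\times S'$ satisfies $\E_{\lambda'}[Z\mid\cE]\le z:=N\Lambda(r)\sqrt{a/L}$.

After removing at most $Z$ vertices, $S$ is at distance larger than $r$ from $S'$. So some $U\in\cU$ satisfies $|S\setminus U|+|S'\cap U|\le b+Z$. By Jensen's inequality, and since $S$ and $S'$ are independent,
\begin{equation}\label{eq:fold1}
\P_{\lambda'}[\cE]\,e^{-a(b+z)}\le\E_{\lambda'}\big[e^{-a(b+Z)}\big]\le\sum_{U\in\cU}\E_{\lambda'}\big[e^{-a|S\setminus U|}\big]\,\E_{\lambda'}\big[e^{-a|S'\cap U|}\big].
\end{equation}
By self-duality, $\hat\xi_{s_i}$ has the law of $\xi^X_{T-s_i}$. Both $s_{i-1}$ and $T-s_i$ lie in $[t-\ell,t]$. By \eqref{eq:timechange}, each of $S$ and $S'$ therefore dominates $\xi^X_t\cap A$ under $\P_\lambda$. Each term of the sum in \eqref{eq:fold1} is then at most
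\[
\E_\lambda\big[e^{-a|\xi^X_t\cap(A\setminus U)|}\big]\,\E_\lambda\big[e^{-a|\xi^X_t\cap U|}\big]\le\E_\lambda\big[e^{-a|\xi^X_t\cap A|}\big],
\]
by Harris' inequality. Taking logarithms completes the proof.
\end{proof}

We iterate this along the radii
\[
r_i=\lceil i^{1-\delta/3}\rceil,\qquad i\ge2 .
\]
They satisfy $r_i\log r_i=o(i)$ and $\sum_ir_i^{-1-\delta}<\infty$.

\begin{corollary}\label{cor:iterate}
For $\lambda_*,\sigma>0$ there is $C_1=C_1(\lambda_*,\sigma,\delta)$ with the following property. Let $\lambda\ge\lambda_*$, and let $L\ge1$ and $J\ge2$ be integers with $\sigma L\le t/4$ and $a/L\le(4/5)^J$. Then for all $j\ge0$,
\[
\Gamma\big(\lambda e^{24\sigma L/t},\,2^{j-5}t\big)\ \ge\ \Gamma^{A,a}(\lambda,t)-C_1aNe^{-J/10}-\sum_{i=J}^{J+j-1}\Sigma^{A,a}(r_i).
\]
\end{corollary}

\begin{proof}
Starting from $t_0=t$ and $\lambda_0=\lambda$, define
\[
L_j=\lceil L(5/4)^j\rceil,\qquad x_j=\sigma L_j/t_j,\qquad t_{j+1}=(2-x_j)t_j,\qquad\lambda_{j+1}=\lambda_j/(1-x_j).
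\]
By induction, $t_j\ge(3/2)^jt$ and $x_j\le2(\sigma L/t)(5/6)^j\le1/2$. Hence $\sum_jx_j\le12\sigma L/t\le3$. It follows that $\lambda_j\le\lambda e^{24\sigma L/t}$ and $t_j\ge e^{-3}2^jt\ge2^{j-5}t$. So the left-hand side in the statement is at least $\Gamma^{A,a}(\lambda_j,t_j)$.

To pass from $(\lambda_j,t_j)$ to $(\lambda_{j+1},t_{j+1})$, apply Proposition \ref{prop:fold} with $L_j$ and $r_{J+j}$. The last terms in that proposition add up to at most $aN\sum_{i\ge J}\Lambda(r_i)(4/5)^{i/2}$, with $\Lambda$ evaluated at $\lambda_*$. This is at most $C_1aNe^{-J/10}$, because $\log\Lambda(r_i)=o(i)$ and $(4/5)^{1/2}<e^{-1/10}$.
\end{proof}

\subsection{Two constructions of separators}

The first construction uses volume growth and has no error.

\begin{lemma}\label{lem:growth}
Suppose that $\sum_x\deg(x)^{1+\delta}\le\Delta N$. Let $R\ge1$ be an integer, and suppose that $|B(x,m)|>\min(m^{1+\delta},N/2)$ for all $x\in A$ and all integers $m\ge R$. Then, for $r\ge4R$,
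\[
\Sigma^{A,a}(r)\le\log2+(64+\Delta)\,N\,r^{-1-\delta}.
\]
\end{lemma}

\begin{proof}
Let $m=\lfloor r/4\rfloor\ge r/8$. Let $W$ be a maximal subset of $A$ with pairwise distances larger than $2m$. The balls of radius $m$ around its points are disjoint, so $|W|\le\max(1,N/m^{1+\delta})$. Every vertex of $A$ is within distance $2m$ of $W$. Thus $A$ is covered by a forest of shortest paths to $W$, consisting of $|W|$ trees of depth at most $2m$.

Obtain $H$ from this forest by deleting all edges at vertices whose degree in $G$ exceeds $r^{2/\delta}$. At most $\Delta N/r^2$ edges are deleted. So $H$ has at most $1+(64+\Delta)Nr^{-1-\delta}$ components, each of diameter at most $r$. Let $\cU$ consist of the intersections of $A$ with unions of components. Two sets at distance larger than $r$ in $H$ do not meet a common component, so the error is $0$.
\end{proof}

The second construction has a small error, but needs only subexponentially many sets.

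\begin{lemma}\label{lem:spectral}
Let $(G_n)$ satisfy \eqref{A1} and converge locally to a nonamenable limit. There are $\alpha>0$, $\vartheta\in(0,1)$, $r_*\ge2$ and sets $A_n\subseteq G_n$, with $|A_n|\ge\alpha|G_n|$ for large $n$, such that for all fixed $r\ge r_*$ and $a>0$,
\[
\Sigma^{A_n,a}(r)\le\big(16a\,\vartheta^{r-1}+o(1)\big)|G_n|\qquad\text{as }n\to\infty.
\]
\end{lemma}

\begin{proof}
By nonamenability, there is $h\in(0,1)$ such that every unimodular percolation with finite clusters closes more than $2h$ edges at $o$ on average. Fix $k$. For large $n$, one cannot break $G_n$ into components of size at most $k$ by deleting at most $hN$ edges. Otherwise, a subsequential local limit of the graphs with these edges marked would contradict the choice of $h$. The same statement therefore holds for some sequence $k=k_n\to\infty$.

By \eqref{A1}, there is $d\ge2$ such that at most $hN/4$ edges touch a vertex of degree larger than $d$. Delete these edges. Then, as long as possible, remove a set $S$ of at most $k_n$ vertices that has fewer than $h|S|/4$ boundary edges in the current graph. Let $H$ be the graph that remains, and let $A_n$ be its vertex set. The deleted edges and the boundary edges of the removed sets number at most $hN/2$ in total. Deleting also the edges of $H$ would leave only components of size at most $k_n$. So $H$ has at least $hN/2$ edges, and $|A_n|\ge hN/d$. We take $\alpha=h/d$ and $r_*=d$.

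Let $P=I-\mathsf L/(2d)$, where $\mathsf L$ is the graph Laplacian of $H$. This is a symmetric stochastic matrix with spectrum in $[0,1]$. Every set of at most $k_n$ vertices of $H$ has edge expansion at least $h/4$. By Cheeger's inequality,
\[
\langle f,Pf\rangle\le\vartheta^2\|f\|_2^2\quad\text{whenever }|\operatorname{supp}f|\le k_n,\qquad\text{where }\vartheta^2=1-\Big(\frac h{8d}\Big)^2 .
\]
For fixed $m$ and large $n$, the balls of radius $m$ in $H$ have at most $k_n$ vertices. Restricting $P$ to such a ball gives $P^m(x,x)\le\vartheta^{2m}$. Taking the trace, at most $\vartheta^mN$ eigenvalues of $P$ exceed $\vartheta$. Since $m$ is arbitrary, the span $\mathcal W$ of the corresponding eigenvectors has dimension $o(N)$.

Now let $m=\lfloor r/2\rfloor$. The ball of radius $\sqrt N$ in $\mathcal W$ has a $\vartheta^m\sqrt N$-net with at most $(3\vartheta^{-m})^{\dim\mathcal W}=e^{o(N)}$ points. Let $\cU$ consist of the sets $\{g\ge1/2\}$, for $g$ in the net.

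Suppose that $S$ and $S'$ are at distance larger than $r$ in $H$. Let $f$ be the indicator of the $m$-neighborhood of $S$ in $H$. Then $P^mf$ equals $1$ on $S$ and $0$ on $S'$. Its distance from $\mathcal W$ is at most $\vartheta^m\sqrt N$, so $\|P^mf-g\|_2\le2\vartheta^m\sqrt N$ for some $g$ in the net. With $U=\{g\ge1/2\}$, we get
\[
|S\setminus U|+|S'\cap U|\le4\|P^mf-g\|_2^2\le16\,\vartheta^{r-1}N.\qedhere
\]
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\subsection{From a fixed time to exponential times}

\begin{proposition}\label{prop:reduce}
Let $(G_n)$ be admissible, let $0<\lambda_1<\lambda_2$, and let $\varepsilon>0$. For every sufficiently large $t$, we have for all large $n$
\[
\sup_{\lambda\in[\lambda_1,\lambda_2]}\big|\log\E_\lambda[\tau_{G_n}]-\Gamma_{G_n}(\lambda,t)\big|\le5\varepsilon|G_n| .
\]
\end{proposition}

\begin{proof}
Lemma \ref{lem:basic}(i) gives $\log\E_\lambda[\tau_G]\le\Gamma(\lambda,t)+\log t$, so only the lower bound needs proof.

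Let $A$ be the set of vertices satisfying the growth condition in \eqref{A2} for all $r\ge R$. By \eqref{A2}, \eqref{eq:pi} and Lemma \ref{lem:basic}(iv), we can fix $R$ and $a$ so that, for large $n$,
\[
\Gamma^{A,a}(\lambda,t)\ge\Gamma(\lambda,t)-\varepsilon N\qquad\text{for all }t\ge1,\ \lambda\le\lambda_2 .
\]
Given $t$ and $\lambda\in[\lambda_1,\lambda_2]$, put
\[
\sigma=1,\qquad L=\lfloor t^{1/4}\rfloor,\qquad J=\lfloor\log_{5/4}(L/a)\rfloor,\qquad\lambda^-=\lambda e^{-24L/t}.
\]
As $t\to\infty$, we have $J\to\infty$ and $\lambda-\lambda^-=O(t^{-3/4})$. By Lemma \ref{lem:basic}(iii),
\[
\Gamma(\lambda,t)-\Gamma(\lambda^-,t)\le CNt^{-1/4}.
\]
Apply Corollary \ref{cor:iterate} at the rate $\lambda^-$, with $\lambda_*=\lambda_1/2$, and bound the separation costs by Lemma \ref{lem:growth}. Since $\sum_ir_i^{-1-\delta}<\infty$, we obtain for all sufficiently large $t$
\[
\Gamma(\lambda,2^{j-5}t)\ge\Gamma(\lambda,t)-4\varepsilon N-j\log2\qquad\text{for all }j\ge0 .
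\]
Take the largest $j\ge0$ for which the right-hand side is at least $\log2$. Then $\P[\tau_G\le2^{j-5}t]\le1/2$, so
\[
\E_\lambda[\tau_G]\ge2^{j-6}t\ge2^{-8}\exp\{\Gamma(\lambda,t)-4\varepsilon N\}.
\]
If there is no such $j$, the same lower bound follows from $\E_\lambda[\tau_G]\ge1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rate}}

The functions $\gamma_t$ of Proposition \ref{prop:fixed} decrease with $t$. Define
\begin{equation}\label{eq:gamma}
\gamma(\lambda)=\lim_{t\to\infty}\gamma_t(\lambda).
\end{equation}
This is nondecreasing in $\lambda$ and depends only on the law of $(\bG,o)$. Proposition \ref{prop:reduce} shows that $|G_n|^{-1}\log\E_\lambda[\tau_{G_n}]\to\gamma(\lambda)$, and that the convergence in \eqref{eq:gamma} is locally uniform in $\lambda$. Each $\gamma_t$ is continuous by Lemma \ref{lem:basic}(iii), so $\gamma$ is continuous. Finally, Markov's inequality and Lemma \ref{lem:basic}(i) give
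\[
\P\big[\,|\log\tau_G-\log\E[\tau_G]|>\varepsilon N\big]\le2e^{-\varepsilon N},
\]
which proves the convergence in probability.\qed

\subsection{Proof of Theorem \ref{thm:law}}

We first check that the diameter $r$ of $G_n$ is $o(N)$. Fix $\varepsilon>0$. By \eqref{A2}, for large $n$, all but $\varepsilon N$ vertices are centers of balls of radius $\lceil N^{1/(1+\delta)}\rceil$ with more than $N/2$ vertices. Any two such balls intersect. By connectedness, every vertex is within distance $\varepsilon N$ of such a center. This proves the claim.

Take $\sigma=r$, so that $q=e^{-o(N)}$. Let $L=\lceil e^{\gamma(\lambda)N/2}\rceil$ and $T=Lr$. Given vertices $x$ and $y$, take $X=\{x\}$, $Y=\{y\}$ and $s_i=ir$. Suppose that $\xi^{\{x\}}_T\ne\varnothing$ and $y\in\xi_T\setminus\xi^{\{x\}}_T$. Then $\cE$ occurs, and $\xi^X_{s_{i-1}}$ and $\hat\xi_{s_i}$ are nonempty for all $i$. Apply Lemma \ref{lem:miss} with $m=1$ to each of the $N^2$ pairs of vertices, and use $p\sqrt{\log(1/p)}\le1$. This shows that the event just described has probability at most $N^2/(q\sqrt L)$. Summing over $x$ and $y$,
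\begin{equation}\label{eq:couple}
\P\big[\varnothing\ne\xi^S_T\ne\xi_T\text{ for some }S\subseteq V\big]\le\varepsilon_n:=\frac{N^4}{q\sqrt L}\longrightarrow0 .
\end{equation}

Write $\tau=\tau_{G_n}$ and let $s,t\ge T$. Comparing with the process restarted from $V$ at time $s-T$ gives
\[
\P[s<\tau\le s+T]\le\varepsilon_n+\P[\tau\le2T].
\]
Comparing with the process restarted from $V$ at time $s$ then gives
\[
0\le\P[\tau>s]\,\P[\tau>t]-\P[\tau>s+t]\le2\varepsilon_n+\P[\tau\le2T].
\]
The right-hand side tends to $0$ by Lemma \ref{lem:basic}(i), since $T=o(\E[\tau])$.

Define $b_n$ by $\P[\tau>b_n]=e^{-1}$. The same lemma shows that $b_n/T\to\infty$. Hence $\P[\tau>ub_n]\to e^{-u}$ for rational $u>0$, and then for all $u>0$ by monotonicity. The bound $\P[\tau>kb_n]\le e^{-k}$ gives uniform integrability, so $\E[\tau]/b_n\to1$.\qed

\subsection{From survival to a lower bound at one time}

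Survival on the limit graph does not directly give a useful lower bound on $\Gamma^{A,a}$. The infection might leave $A$ for good, or the paths from many sources might share a bottleneck. The next proposition deals with both problems and loses only a logarithmic factor against the trivial upper bound $aN$. We follow independent infections from sparse sources until they first become crowded, and then use self-duality to send them back to $A$.

\begin{proposition}\label{prop:seed}
Let $(G_n)$ converge locally to $(\bG,o)$, and suppose that $\lambda_c(\bG)<\lambda_0<\lambda$ almost surely. Let $\alpha>0$, and let $A_n\subseteq G_n$ satisfy $|A_n|\ge\alpha|G_n|$ for large $n$. There is $c>0$ with the following property. For every $a\in(0,1/15]$ there is $T_a<\infty$ such that, for all large $n$,
\[
\Gamma^{A_n,a}(\lambda,t)\ge\frac{c\,a\,|G_n|}{(1+\log t)^2}\qquad\text{for some }t\in[1,T_a].
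\]
\end{proposition}

\begin{proof}
Choose $\beta\in(1,e^{1/3}]$ with $\beta^5\lambda_0\le\lambda$. Put
\[
\eta=\log\beta,\qquad\eta'=\eta/10,\qquad I_k=[\beta^k,\beta^{k+1})\quad(k\ge0).
\]
For a function $\kappa$ on $V$, write $\kappa(S)=\sum_{y\in S}\kappa(y)$.

\medskip\noindent\emph{Step 1: killing infections where they are crowded.}
Given functions $\kappa_k:V\to[0,\infty)$, define a Markov process $(\zeta_u)$ as follows. During $[0,1)$ it has recoveries but no transmissions. During $I_k$ it evolves as a contact process with rate $\lambda_0$, and in addition it is \emph{killed}, that is, sent to $\varnothing$, at rate $\kappa_k(\zeta_u)$. Let $\bm$ be $a$ times the sum, over $x\in A$, of the laws of this process started from $\{x\}$. This measure has total mass at most $N$. Define
\[
\rho_k(y)=\int_{I_k}\bm[y\in\zeta_u]\,\frac{du}u,\qquad\mu_k=\int_{I_k}\bm[\kappa_k(\zeta_u)]\,du .
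\]
Thus $\mu_k$ is the mass killed during $I_k$, and $\kappa_k(y)\rho_k(y)\le\mu_k\le N$.

We choose $\kappa_0,\kappa_1,\dots$ successively so that, for all $y$,
\begin{equation}\label{eq:kappa}
\rho_k(y)\le2\eta',\qquad\text{and}\qquad\rho_k(y)\ge\eta'\ \text{ whenever }\kappa_k(y)>0 .
\end{equation}
Given the earlier choices, $\rho_k$ is a continuous function of $\kappa_k$. Brouwer's theorem, applied on the cube $[0,N/\eta']^V$, gives a solution of
\[
\kappa_k(y)=\frac N{\eta'}\min\Big(1,\big(\rho_k(y)/\eta'-1\big)^+\Big),\qquad y\in V.
\]
The second part of \eqref{eq:kappa} is then clear. If the first part failed at $y$, we would have $\kappa_k(y)\rho_k(y)>2N$, which is impossible.

\medskip\noindent\emph{Step 2: a positive fraction of the mass is killed.}
Let $\theta(\bG,o)$ be the probability that, at rate $\lambda_0$, the infection from $o$ reaches infinitely many vertices. It is almost surely positive, so there is $\theta_0>0$ with $\P[\theta(\bG,o)\ge\theta_0]>1-\alpha/2$. Put $c_1=\alpha\theta_0/(4e)$ and $M=2/(c_1a)$. Take $T$ and $K$ from Lemma \ref{lem:large}, applied with $\lambda_0$, $M$ and $\varepsilon=\theta_0/2$.

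The probability of infecting at least $K$ vertices from $x$ depends only on $B(x,K)$. For large $n$, it is therefore at least $\theta_0$ for at least $\alpha N/2$ vertices of $A$. Let $\bar\zeta$ be the process without killing, coupled so that $\zeta=\bar\zeta$ until the killing time. The initial vertex is still infected at time $1$ with probability $e^{-1}$, so
\[
\bm\Big[\int_1^{1+T}|\bar\zeta_u|\,du\ge MT\Big]\ge c_1aN .
\]
On the other hand, \eqref{eq:kappa} gives
\[
\int_1^{1+T}\bm[|\zeta_u|]\,du\le2\eta'N\sum_{k:\,\beta^k\le1+T}\beta^{k+1}\le\frac{2\eta'\beta^2}{\beta-1}N(1+T)\le NT.
\]
So, among the trajectories in the previous event, those not killed by time $1+T$ have mass at most $N/M=c_1aN/2$. Mass at least $c_1aN/2$ is therefore killed by that time. Since $\sum_{k\ge0}(k+1)^{-2}<2$, we can fix $k$ with
\begin{equation}\label{eq:mu}
\beta^k\le1+T\qquad\text{and}\qquad\mu_k\ge\frac{c_1aN}{4(k+1)^2}.
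\end{equation}

\medskip\noindent\emph{Step 3: a drift inequality.}
For $S\subseteq V$, let $f_u(S)=\bm[\zeta_u\cap S\ne\varnothing]$. Let $D_u(S)=\bm[\kappa_j(\zeta_u);\,\zeta_u\cap S\ne\varnothing]$ for $u\in I_j$, and $D_u=0$ for $u<1$. We have $\nabla_yf_u(S)=\bm[\zeta_u\cap(S\cup\{y\})=\{y\}]$. Listing the transitions that change whether $\zeta_u$ meets $S$, we get for almost every $u$
\begin{equation}\label{eq:fu}
\partial_uf_u(S)=-\sum_{x\in S}\nabla_xf_u(S)+\lambda_0\one_{\{u\ge1\}}\sum_{(x,y)\in\partial S}\nabla_yf_u(S)-D_u(S).
\end{equation}
Now average over time changes:
\[
F_s=\int_\beta^{\beta^4}f_{vs}\,\frac{dv}v,\qquad\bar D_s=\int_\beta^{\beta^4}D_{vs}\,\frac{dv}v .
\]
The interval $[\beta s,\beta^4s]$ meets at most four of the $I_j$, and $\bm[y\in\zeta_u]\le a$ for $u<1$. So \eqref{eq:kappa} gives
\[
0\le\nabla_yF_s\le8\eta'+3\eta a\le\eta .
\]
Also $F_0(S)=3\eta a|S\cap A|\le a|S\cap A|$. By \eqref{eq:fu},
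\[
\partial_sF_s(S)\le-\beta\sum_{x\in S}\nabla_xF_s(S)+\beta^4\lambda_0\sum_{(x,y)\in\partial S}\nabla_yF_s(S)-\bar D_s(S).
\]
For $0\le z\le\eta$, we have $e^z-1\le\beta z$ and $1-e^{-z}\ge z/\beta$. With $\cL$ the generator \eqref{eq:gen} at rate $\lambda$, this gives
\[
e^{F_s}\cL e^{-F_s}(S)\le\beta\sum_{x\in S}\nabla_xF_s(S)-\frac\lambda\beta\sum_{(x,y)\in\partial S}\nabla_yF_s(S).
\]
Adding the last two inequalities and using $\lambda\ge\beta^5\lambda_0$,
\begin{equation}\label{eq:drift}
\partial_sF_s+e^{F_s}\cL e^{-F_s}\le-\bar D_s .
\end{equation}

\medskip\noindent\emph{Step 4: going out and coming back.}
Let $Q=[\beta^{k-3},\beta^{k-1}]$ and $t=\beta^{k-3}+\beta^{k-1}$. The reflection $s\mapsto t-s$ preserves $Q$. For $s\in Q$, the interval $[\beta s,\beta^4s]$ contains $I_k$. With $w=\eta'\kappa_k$, it follows from \eqref{eq:kappa} that, for $s\in Q$,
\begin{equation}\label{eq:Dlower}
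\bar D_s(S)\ge\int_{I_k}\bm[\kappa_k(\zeta_u);\,\zeta_u\cap S\ne\varnothing]\,\frac{du}u\ge\sum_{y\in S}\kappa_k(y)\rho_k(y)\ge w(S).
\end{equation}
Let $X$ be as in the definition of $\Gamma^{A,a}$, and let $W_s=\int_{Q\cap[0,s]}w(\xi^X_u)\,du$. By \eqref{eq:drift} and \eqref{eq:Dlower}, the process $\exp\{-F_{t-s}(\xi^X_s)+W_s\}$, $0\le s\le t$, is a supermartingale under $\P_\lambda$. Hence $\E[\exp\{-a|\xi^X_t\cap A|+W_t\}]\le1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:leg1}
e^{-\Gamma^{A,a}(\lambda,t)}\le\E\big[e^{-\frac a2|\xi^X_t\cap A|}\big]\le\E\big[e^{-W_t}\big]^{1/2}.
\end{equation}

Now $\E[e^{-W_t}]$ is the probability that no infection path leads from $X\times\{0\}$ to an independent Poisson set of intensity $w$ on $V\times Q$. Reversing time,
\[
\E[e^{-W_t}]=\E\big[e^{-a|\xi'_t\cap A|}\big],
\]
where $\xi'$ is a contact process with rate $\lambda$ that starts from $\varnothing$ and in which each $y$ is infected spontaneously at rate $w(y)$ during $Q$. For $s\in Q$, the spontaneous infections add to the left-hand side of \eqref{eq:drift} the term
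\[
-\sum_{y\notin S}w(y)\big(1-e^{-\nabla_yF_s(S)}\big)\le-\frac{\eta'}\beta\int_{I_k}\bm[\kappa_k(\zeta_u);\,\zeta_u\cap S=\varnothing]\,\frac{du}u .
\]
Combine this with \eqref{eq:drift} and the first inequality in \eqref{eq:Dlower}. Whatever the configuration $S$, the total is at most
\[
-\frac{\eta'}\beta\int_{I_k}\bm[\kappa_k(\zeta_u)]\,\frac{du}u\le-\frac{\eta'\mu_k}{\beta^{k+2}} .
\]
So the mean of $\exp\{-F_{t-s}(\xi'_s)\}$ decays at least at this exponential rate during $Q$, and it does not increase outside $Q$. Since $Q$ has length $\beta^{k-3}(\beta^2-1)$,
\[
\E[e^{-W_t}]\le\exp\big\{-\eta'(\beta^2-1)\beta^{-5}\mu_k\big\}.
\]
Finally, $\beta^k\le t\le2\beta^k$. So $1\le t\le T_a:=2(1+T)$ and $k+1\le(1+\log t)/\eta$. The proposition now follows from \eqref{eq:mu} and \eqref{eq:leg1}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:threshold}}

\noindent\emph{The case $\lambda\le\lambda_c$.} For $\lambda<\lambda_c$ this is essentially Theorem \ref{thm:known}(ii), and we include the short argument. On $\bG$, the infection from $o$ almost surely stays in a finite set, and hence dies out. Given $\varepsilon>0$, there are $R$ and $t$ such that, with probability at least $1-\varepsilon$, it stays in $B(o,R)$ and dies by time $t$. By local convergence and self-duality, $\limsup_n\E[|\xi_t|]/N\le\varepsilon$. Lemma \ref{lem:basic}(ii) and \eqref{eq:pi} give $\gamma(\lambda)\le\gamma_{t+1}(\lambda)\le C\sqrt\varepsilon$. Thus $\gamma(\lambda)=0$. If $\lambda_c>0$, then $\gamma(\lambda_c)=0$ by continuity.

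\medskip\noindent\emph{The case $\lambda>\lambda_c$.} Choose $\lambda_c<\lambda_0<\lambda_1<\lambda$, and $\sigma\in(0,1/4]$ with $\lambda_1e^{24\sigma}\le\lambda$. Take $A_n$, $\vartheta$ and $r_*$ from Lemma \ref{lem:spectral}. Take $c$ from Proposition \ref{prop:seed}, applied with the rates $\lambda_0<\lambda_1$, and let $C_1=C_1(\lambda_1,\sigma,\delta)$. Since $r_i\ge i^{2/3}$, there is $J_0\ge2$ such that $r_{J_0}\ge r_*$ and
\begin{equation}\label{eq:J0}
C_1e^{-J/10}+16\sum_{i\ge J}\vartheta^{r_i-1}\le\frac c{2J^2}\qquad\text{for all }J\ge J_0 .
\end{equation}
Fix $a\in(0,1/15]$ so small that
\[
J(t):=\big\lfloor\log_{5/4}(\lfloor t\rfloor/a)\big\rfloor\ge\max(J_0,\,1+\log t)\qquad\text{for all }t\ge1 .
\]
For large $n$, Proposition \ref{prop:seed} gives $t\in[1,T_a]$, possibly depending on $n$, with
\[
\Gamma^{A_n,a}(\lambda_1,t)\ge\frac{caN}{J(t)^2}.
\]
Fix $j\ge5$ and apply Corollary \ref{cor:iterate} with $L=\lfloor t\rfloor$ and $J=J(t)$. As $n$ varies, only finitely many radii $r_i$ occur, so the terms $o(N)$ in Lemma \ref{lem:spectral} add up to $o(N)$. By \eqref{eq:J0} and the monotonicity of $\Gamma$,
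\[
\Gamma(\lambda,2^{j-5})\ge\Gamma\big(\lambda_1e^{24\sigma L/t},2^{j-5}t\big)\ge\frac{caN}{2J(T_a)^2}-o(N).
\]
Hence $\gamma_{2^{j-5}}(\lambda)\ge ca/(2J(T_a)^2)$ for every $j\ge5$. This bound does not depend on $j$, so \eqref{eq:gamma} gives $\gamma(\lambda)>0$.\qed

\section{Appendix: proofs of the fixed-time results}

\subsection{Proof of Proposition \ref{prop:fixed}}

Fix $\lambda$ and $t$. An edge carries no transmission in $[0,t]$ with probability $e^{-2\lambda t}$, so deleting it changes $\Gamma$ by at most $2\lambda t$. By \eqref{A1}, deleting all edges at vertices of degree larger than $d$ changes $\Gamma/N$ by at most $2\lambda t\Delta d^{-\delta}$. This operation preserves local convergence. Next,
\[
\Phi(G):=-\log\E\big[e^{-a|\xi_t|}\big]
\]
lies between $\Gamma^{V,a}$ and $\Gamma$. By Lemma \ref{lem:basic}(iv), it is within $Ce^{-a}N$ of $\Gamma$.

It is therefore enough to prove the following for fixed $a$ and $d$. If $G$ and $G'$ are finite graphs with degrees at most $d$, not necessarily connected, then for every integer $K\ge1$,
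\begin{equation}\label{eq:compare}
\frac{\Phi(G')}{|G'|}\le\frac{\Phi(G)}{|G|}+C\big(K^{-1/2}+\mathrm{TV}_{K+2}\big).
\end{equation}
Here $C=C(\lambda,t,a,d)$, and $\mathrm{TV}_R$ is the total variation distance between the laws of the rooted $R$-balls around uniform vertices of $G$ and of $G'$.

\medskip\noindent\emph{Step 1: a control problem.}
On either graph, let $g_s(S)=-\log\E[e^{-a|\xi^S_{t-s}|}]$. By Harris' inequality, $0\le\nabla_xg_s\le g_s(\{x\})\le M:=a+\lambda dt$. The backward equation reads
\[
\partial_sg_s(S)=\sum_{y\in S}\big(e^{\nabla_yg_s(S)}-1\big)+\lambda\sum_{(x,y)\in\partial S}\big(e^{-\nabla_yg_s(S)}-1\big).
\]
Consider a set-valued jump process $(\chi_s)$, started from the whole vertex set, with the following bounded predictable rates. Each $y\in\chi$ is removed at rate $p_y$. Each $(x,y)\in\partial\chi$ causes $y$ to be added at rate $\lambda p_{xy}$. Further additions of vertices are allowed. With $\varphi(p)=p\log p-p+1\ge0$, define the cost rates
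\[
c_y=\one_{\{y\in\chi\}}\varphi(p_y),\qquad c_{xy}=\one_{\{(x,y)\in\partial\chi\}}\varphi(p_{xy}).
\]
We have $e^z-1-pz\ge-\varphi(p)$, with equality when $p=e^z$. Since $g_s$ is increasing, the drift of $g_s(\chi_s)$ is at least $-\sum_yc_y-\lambda\sum_{(x,y)}c_{xy}$. Therefore
\begin{equation}\label{eq:control}
\Phi\le\E\Big[a|\chi_t|+\int_0^t\sum_y\Big(c_y+\lambda\sum_{x\sim y}c_{xy}\Big)ds\Big].
\end{equation}
Equality holds when $p_y=e^{\nabla_yg_s(\chi_{s-})}$, $p_{xy}=e^{-\nabla_yg_s(\chi_{s-})}$, and there are no further additions.

From now on, $\chi$, $p$ and $c$ refer to this optimal process on $G$. We set $p_y=0$ if $y\notin\chi_{s-}$, and $p_{xy}=0$ if $(x,y)\notin\partial\chi_{s-}$. We construct $\chi$ from the following independent Poisson processes, which we call the \emph{noise}. Each vertex carries points $(s,z)\in[0,t]\times[0,e^M]$ with intensity $1$. Each oriented edge carries points $(s,z)\in[0,t]\times[0,1]$ with intensity $\lambda$. A point at $y$ removes $y$ if $z<p_y(s)$, and a point at $(x,y)$ adds $y$ if $z<p_{xy}(s)$.

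\medskip\noindent\emph{Step 2: local averages.}
Give $G'$ its own noise, and fix $R\ge2$. Let $y$ be a vertex of $G$ or $G'$. Call $y$ \emph{good} if there is a root-preserving isomorphism from $B(y,R)$ onto an $R$-ball of $G$. In that case, choose one uniformly among all such maps. Use it to transport the noise of $B(y,R)$ to $G$, and sample fresh noise on the rest of $G$. Run the optimal process, and pull back its states and rates to $B(y,R)$. Write $\mathbf P_y$ and $\mathbf E_y$ for probability and expectation in this experiment, with the noise of $B(y,R)$ held fixed. Put
\[
\psi_s(y)=\mathbf P_y[y\in\chi_s]\ \text{ if $y$ is good},\qquad\psi_s(y)=1\ \text{ otherwise}.
\]
The value $\psi_s(y)$ depends only on the noise up to time $s$. Let $y$ be good. Under $\mathbf P_y$, the state of $y$ can change only at the prescribed points on $y$ and on the edges into $y$. So $\psi_s(y)$ is constant between these points. At a point $(s,z)$ on $y$, it decreases by $\mathbf P_y[p_y(s)>z]$. At a point $(s,z)$ on $(x,y)$, it increases by $\mathbf P_y[p_{xy}(s)>z]$. Both amounts depend only on the noise before time $s$.

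\medskip\noindent\emph{Step 3: level sets.}
For $u\in(0,1)$, the process $\chi^u_s=\{y\in G':\psi_s(y)>u\}$ is of the kind considered in Step 1. We compute its cost rates, integrated over $u$, and omit the time variable. We use the following fact: for a random variable $p\ge0$, the function $v\mapsto\mathrm{Leb}\{z>0:\mathbf P[p>z]>v\}$ on $(0,1)$ has the law of $p$, and it is positive exactly when $v<\mathbf P[p>0]$.

Let $y$ be good. For $u<\psi(y)$, the vertex $y$ leaves $\chi^u$ at rate
\[
p^u_y=\mathrm{Leb}\{z>0:\mathbf P_y[p_y>z]\ge\psi(y)-u\}.
\]
Since $\mathbf P_y[p_y>0]=\psi(y)$, we get $\int_0^{\psi(y)}\varphi(p^u_y)\,du=\mathbf E_y[c_y]$.

For $u\ge\psi(y)$, the points on $(x,y)$ add $y$ to $\chi^u$ at rate $\lambda p^u_{xy}$, where
\[
p^u_{xy}=\mathrm{Leb}\{z>0:\mathbf P_y[p_{xy}>z]>u-\psi(y)\}\in[0,1].
\]
With $m=\mathbf P_y[x\in\chi,\,y\notin\chi]$, we get in the same way $\int_{\psi(y)}^{\psi(y)+m}\varphi(p^u_{xy})\,du=\mathbf E_y[c_{xy}]$. A cost is charged only for $\psi(y)\le u<\psi(x)$; for larger $u$, these jumps count as further additions. Since $\psi(y)+m\ge\mathbf P_y[x\in\chi]$ and $0\le\varphi\le1$ on $[0,1]$, the integrated cost rate of $(x,y)$ is at most
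\[
\mathbf E_y[c_{xy}]+\big|\psi(x)-\mathbf P_y[x\in\chi]\big| .
\]

Integrating \eqref{eq:control} for $\chi^u$ over $u$ now gives $\Phi(G')\le\sum_{y\in G'}\Psi(y)$. Here $\Psi(y)=a+t$ if $y$ is not good, and otherwise
\[
\Psi(y)=\E\Big[a\psi_t(y)+\int_0^t\mathbf E_y\Big[c_y+\lambda\sum_{x\sim y}c_{xy}\Big]ds\Big]+\lambda\sum_{x\sim y}\int_0^t\E\big|\psi_s(x)-\mathbf P_y[x\in\chi_s]\big|\,ds .
\]
The quantity $\Psi(y)$ is a function of the rooted ball $B(y,R+1)$, bounded by a constant $C(\lambda,t,a,d)$. Hence
\begin{equation}\label{eq:Psi}
\frac{\Phi(G')}{|G'|}\le\frac1{|G|}\sum_{y\in G}\Psi(y)+C\,\mathrm{TV}_{R+1}.
\end{equation}

\medskip\noindent\emph{Step 4: choice of the radius.}
For a uniform vertex $y$ of $G$, the measure $\mathbf P_y$ is the conditional law of the process around $y$, given the isomorphism class of $B(y,R)$ with its noise. By the equality case of \eqref{eq:control}, the first term of $\Psi$ averages over $G$ to $\Phi(G)/|G|$.

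For the second term, let $(x,y)$ be a uniform oriented edge of $G$. Let $\mathcal F_R$ be generated by the isomorphism class of $B(y,R)$, with its noise and with $x$ distinguished. Let $\mathcal F'_R$ be generated by that of $B(x,R)$, with its noise and with $y$ distinguished. An isomorphism of balls determines the image of the distinguished edge, and all edges of the same class are the image under equally many isomorphisms. Therefore
\[
Z_R:=\P[x\in\chi_s\mid\mathcal F_R]=\mathbf P_y[x\in\chi_s],\qquad Z'_R:=\P[x\in\chi_s\mid\mathcal F'_R]=\psi_s(x).
\]
Both $\mathcal F_R$ and $\mathcal F'_R$ lie between $\mathcal F_{R-1}$ and $\mathcal F_{R+1}$. By orthogonality of martingale increments,
\[
\E|Z_R-Z'_R|\le2\big(\E[Z_{R+1}^2]-\E[Z_{R-1}^2]\big)^{1/2}.
\]
For each $s$, the differences in parentheses sum to at most $2$ over $R\ge2$. So some $R\in\{2,\dots,K+1\}$ satisfies $\int_0^t\E|Z_R-Z'_R|\,ds\le2t\sqrt{2/K}$. There are at most $d|G|$ oriented edges, so \eqref{eq:Psi} with this $R$ gives \eqref{eq:compare}.\qed

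\subsection{Proof of Lemma \ref{lem:large}}

We may assume that $M$ is an integer. Call a configuration \emph{small} if it has between $1$ and $2M$ vertices. If the process is alive at time $T$ and the integral is less than $MT$, then it spends at least half of $[0,T]$ in small configurations. Fix $D\ge1$ and distinguish two kinds of small configurations.

Suppose first that some infected vertex has degree at least $D+2M$. Then the size of the configuration increases at rate at least $\lambda D$. The number of upward jumps from small configurations is at most $2M$ plus the number of downward jumps from configurations of size at most $2M+1$. Its mean over $[0,T]$ is thus at most $2M+(2M+1)T\le5MT$. So the expected time spent in configurations of the first kind is at most $5MT/(\lambda D)$.

From any other small configuration, the process dies within one unit of time with probability at least some $p=p(\lambda,D,M)>0$. If $\tau$ is its extinction time, the expected time spent in such configurations is at most $p^{-1}\int_0^\infty\P[s<\tau\le s+1]\,ds\le1/p$. By Markov's inequality,
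\[
\P\Big[\tau>T,\ \int_0^T|\xi^{\{x\}}_s|\,ds<MT\Big]\le\frac{10M}{\lambda D}+\frac2{pT}.
\]
Choose $D$, and then $T$, so that this is at most $\varepsilon/2$.

Finally, list the vertices in the order of their first infection. The durations of their first infectious periods can be read from a sequence of independent $\mathrm{Exp}(1)$ variables. If at least $K$ vertices are infected and $\tau\le T$, then the first $K$ of these variables are all at most $T$. This has probability $(1-e^{-T})^K$, which is at most $\varepsilon/2$ for large $K$.\qed

\begin{thebibliography}{MMVY16}
\small

\bibitem[AB87]{AB87} M.~Aizenman and D.~Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108 (1987).

\bibitem[AJ07]{AJ07} M.~Aizenman and P.~Jung. On the critical behavior at the lower phase transition of the contact process. \emph{ALEA} 3 (2007).

\bibitem[AKN87]{AKN87} M.~Aizenman, H.~Kesten and C.~Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.} 111 (1987).

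\bibitem[AL07]{AL07} D.~Aldous and R.~Lyons. Processes on unimodular random networks. \emph{Electron. J. Probab.} 12 (2007).

\bibitem[BLS99]{BLS99} I.~Benjamini, R.~Lyons and O.~Schramm. Percolation perturbations in potential theory and random walks. In \emph{Random Walks and Discrete Potential Theory}, Cambridge University Press, 1999.

\bibitem[BS01]{BS01} I.~Benjamini and O.~Schramm. Recurrence of distributional limits of finite planar graphs. \emph{Electron. J. Probab.} 6 (2001).

\bibitem[CGOV84]{CGOV84} M.~Cassandro, A.~Galves, E.~Olivieri and M.~E.~Vares. Metastable behavior of stochastic dynamics: a pathwise approach. \emph{J. Stat. Phys.} 35 (1984).

\bibitem[CMMV14]{CMMV14} M.~Cranston, T.~Mountford, J.-C.~Mourrat and D.~Valesin. The contact process on finite homogeneous trees revisited. \emph{ALEA} 11 (2014).

\bibitem[DS88]{DS88} R.~Durrett and R.~Schonmann. The contact process on a finite set II. \emph{Ann. Probab.} 16 (1988).

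\bibitem[Fl78]{Fl78} W.~Fleming. Exit probabilities and optimal stochastic control. \emph{Appl. Math. Optim.} 4 (1978).

\bibitem[JLM25]{JLM25} B.~Jahnel, L.~L\"uchtrath and C.~M\"onch. Phase transitions for contact processes on sparse random graphs via metastability and local limits. arXiv:2505.22471.

\bibitem[LS17]{LS17} S.~Lalley and W.~Su. Contact processes on random regular graphs. \emph{Ann. Appl. Probab.} 27 (2017).

\bibitem[Li99]{Lig} T.~Liggett. \emph{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes}. Springer, 1999.

\bibitem[Lo83]{Lo83} L.~Lov\'asz. Submodular functions and convexity. In \emph{Mathematical Programming: The State of the Art}, Springer, 1983.

\bibitem[Mo93]{Mo93} T.~Mountford. A metastable result for the finite multidimensional contact process. \emph{Canad. Math. Bull.} 36 (1993).

\bibitem[Mo99]{Mo99} T.~Mountford. Existence of a constant for finite system extinction. \emph{J. Stat. Phys.} 96 (1999).

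\bibitem[MMVY16]{MMVY16} T.~Mountford, J.-C.~Mourrat, D.~Valesin and Q.~Yao. Exponential extinction time of the contact process on finite graphs. \emph{Stochastic Process. Appl.} 126 (2016).

\bibitem[MV16]{MV16} J.-C.~Mourrat and D.~Valesin. Phase transition of the contact process on random regular graphs. \emph{Electron. J. Probab.} 21 (2016).

\bibitem[NNS22]{NNS22} D.~Nam, O.~Nguyen and A.~Sly. Critical value asymptotics for the contact process on random graphs. \emph{Trans. Amer. Math. Soc.} 375 (2022).

\bibitem[SV17]{SV17} B.~Schapira and D.~Valesin. Extinction time for the contact process on general graphs. \emph{Probab. Theory Related Fields} 169 (2017).

\bibitem[SV18]{SV18} B.~Schapira and D.~Valesin. Exponential rate for the contact process extinction time. arXiv:1806.04491.

\bibitem[Ta96]{Ta96} M.~Talagrand. How much are increasing sets positively correlated? \emph{Combinatorica} 16 (1996).

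\end{thebibliography}
\end{document}
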